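\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\L}{\mathbb L}
\renewcommand{\P}{\mathbb P}
\newcommand{\mO}{\mathcal O}
\newcommand{\mE}{\mathcal E}
\newcommand{\mY}{\mathcal Y}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\lcm}{lcm}
\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{mainrmk}[mainthm]{Remark}
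\newtheorem{mainquestion}[mainthm]{Question}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\numberwithin{equation}{section}

\title{Optimal covers in the relative $p$-adic monodromy theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a de Rham $p$-adic local system of rank $n$ on a smooth projective curve over a $p$-adic field becomes semistable on a cover whose degree divides an explicit integer $M(n,p)$, and that this integer is optimal. This sharpens the monodromy theorem of Diao--Moon--Yao. We also disprove the conjecture of Liu--Zhu that a finite \'etale cover always suffices: over every $p$-adic field, there is a de Rham $\Z_p$-local system on a smooth, separated, quasi-compact rigid space which does not become semistable on any finite \'etale cover.
\end{abstract}

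\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix a prime $p$ and a complete discretely valued extension $K$ of $\Q_p$ whose residue field $k$ is perfect. Diao, Moon and Yao \cite{DMY} proved that a de Rham local system on a smooth projective curve over $K$ becomes semistable on some finite cover. Their cover comes from a compactness argument, which controls neither its degree nor its ramification. This article addresses both points. For $n\ge1$, put
\[
M(n,p)=p^{\mu(n,p)}\cdot\lcm(p-1,p^2-1,\ldots,p^n-1),\qquad
\mu(n,p)=\sum_{i\ge0}\Big\lfloor \frac{n}{p^i(p-1)}\Big\rfloor .
\]

\begin{mainthm}\label{thm:degree}
Let $X$ be a smooth projective geometrically connected curve over $K$, and let $\L$ be a de Rham $\Z_p$-local system of rank $n$ on $X$. Consider the finite covers $f\colon X'\to X_{K'}$, with $K'/K$ finite, such that $X'$ is a smooth projective geometrically connected curve with semistable reduction over $\mO_{K'}$ and $f^*\L$ is semistable.
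\begin{enumerate}
\item The degrees of these covers are exactly the positive multiples of a single integer $d(\L)$, and $d(\L)$ divides $M(n,p)$.
\item For every $n$ there is a pair $(X,\L)$, defined over a finite extension of $K$, with $d(\L)=M(n,p)$.
\end{enumerate}
\end{mainthm}

The bound is independent of the curve, of $K$, and of the Hodge--Tate weights. In rank $2$ it equals $24$ for $p=2,3$ and $p^2-1$ for $p\ge5$.

We turn to ramification. Liu and Zhu \cite[Remark 1.4]{LZ} predicted that, in any dimension, a de Rham local system becomes semistable at all classical points of some finite \emph{\'etale} cover. Lawrence and Li \cite{LL} state this for quasi-compact spaces, and it is recorded as open in \cite{ABLRS,DMY,Du}. Our second result shows that it is false.

\begin{mainthm}\label{thm:counter}
For every $K$ there exist a smooth, separated, quasi-compact, geometrically connected rigid space $X$ over $K$ and a de Rham $\Z_p$-local system $\L$ of rank $6$ on $X$ with the following property. For every finite \'etale surjection $Y\to X$, there is a classical point of $Y$ at which $\L$ is not semistable.
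\end{mainthm}

\begin{mainrmk}
Finite extensions of $K$ are included among the covers $Y$. The local system has Hodge--Tate weights $0$ and $1$, is crystalline at a $K$-point, and is \'etale locally the Tate module of a $p$-divisible group. The dimension of $X$ is large, and we have not tried to reduce it.
\end{mainrmk}

The construction uses the ordinary locus of a family of elliptic curves in an essential way, and $X$ is not proper. We do not settle the following case.

\begin{mainquestion}
Does the prediction of Liu--Zhu hold for smooth projective varieties of dimension at least $2$?
\end{mainquestion}

\subsection{Semistable local systems}\label{ss:inputs}

We use the definitions of \cite[\S1.2]{DMY}. Thus a local system on the generic fiber of a semistable formal scheme is \emph{semistable} if it is associated with a finite locally free log $F$-isocrystal on the special fiber. It is \emph{pointwise semistable} if its stalk at each classical point is a semistable representation. Theorem~\ref{thm:degree} relies on three known results.

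\begin{enumerate}
\item[(A)] For $(X,\L)$ as in Theorem~\ref{thm:degree}, at least one cover of the stated kind exists \cite[Theorem 1]{DMY}.
\item[(B)] On the generic fiber of a semistable formal scheme, a $\Z_p$-local system is semistable if and only if it is pointwise semistable \cite[Theorem 1.1]{GY}.
\item[(C)] The associated log $F$-isocrystal can be chosen functorially, and compatibly with pullback along morphisms of semistable formal schemes over finite extensions of $\mO_K$. Indeed, by \cite{DLMS}, \'etale realization identifies analytic log prismatic $F$-crystals with semistable local systems, and one takes the crystalline realization. Over $\Spf\mO_L$, its value on the Teichm\"uller lift of the log point is naturally Fontaine's $D_{\mathrm{st},L}$, by the Hyodo--Kato isomorphism (see \cite{Bei} and the point case in \cite{GY}).
\end{enumerate}

\subsection{Related results}

Shimizu proved potential semistability near classical points \cite{Shi2}, and on a finite \'etale cover when there is a single Hodge--Tate weight \cite{Shi1}. After \cite{DMY}, Du \cite[Theorem 1.4]{Du} proved the local statement in all dimensions: every adic point has a neighborhood with a finite \'etale cover on which a given de Rham local system is pointwise semistable. Theorem~\ref{thm:counter} shows that the passage to a neighborhood cannot be omitted there, even on a quasi-compact space. The closest earlier negative result is due to Lawrence--Li \cite{LL}, who showed that an extension of the base field alone does not suffice.

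The finite monodromy groups of abelian varieties were bounded by Silverberg--Zarhin \cite{SZ}. Philip \cite{Phi} expressed the degree of semistable reduction of an abelian variety over a number field in terms of these groups, and related it to Minkowski's bound. Theorem~\ref{thm:degree} is an analogue for arbitrary de Rham local systems on curves. The use of functoriality to compare a group action on an isocrystal with inertia at classical points follows Guo--Yang \cite{GY}.

\subsection{Outline of the proofs}

For Theorem~\ref{thm:degree}, we take an equivariant semistable model of a Galois cover provided by (A). The stabilizer of a point $y$ of the special fiber acts on the fiber of the isocrystal through a group $\Phi_y$ of order dividing $M(n,p)$ (\S\ref{sec:inertia}). We then build a cover of degree $\lcm_y|\Phi_y|$ in characteristic $p$ and lift it (\S\ref{sec:cover}). No extra factor in the degree appears, because gerbes under $p$-groups on curves over $\bar k$ are neutral.

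For Theorem~\ref{thm:counter}, we start from the moduli space of abelian threefolds with potentially good reduction. Level structures of $p$-power order do not make the universal family semistable, whereas level structures prime to $p$ do. We attach further spaces in such a way that the $p$-adic Tate module extends but the prime-to-$p$ covers do not. The first is an elliptic surface containing a loop which is pro-$p$ in the fundamental group. The congruence subgroup property and Hecke correspondences then transmit this constraint to the moduli space (\S\S\ref{sec:blocks}--\ref{sec:proof}). The glued space is singular, and we thicken it to a smooth one by Grothendieck--Messing theory (\S\ref{sec:BT}). Two devices are borrowed from complex geometry: linear sections of locally symmetric varieties, as in \cite{Tol}, and reducible varieties with prescribed fundamental group, as in \cite{KK}.

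\subsection{Notation and convention}

Rigid spaces are regarded as adic spaces, and $\pi_1$ is the profinite group classifying finite \'etale covers of the component of the base point. We write $\varpi$ for a uniformizer of $K$, and $I_L\subset\Gal_L$ for the inertia group of a finite extension $L/K$. Elementary matrices are denoted by $e_{ij}(a)$, and $e_{ij}=e_{ij}(1)$. We use rigid GAGA over affinoid bases without comment. In particular, pullback to a projective bundle is an equivalence on finite \'etale covers.

\section{Inertia on a semistable model}\label{sec:inertia}

In \S\S\ref{sec:inertia}--\ref{sec:cover}, let $(X,\L)$ be as in Theorem~\ref{thm:degree}. A finite cover $X'\to X_{K'}$ by a smooth projective curve, possibly disconnected, is \emph{good} if $\L$ is pointwise semistable on $X'$. Goodness persists under field extensions and further covers. By (B) and the semistable reduction theorem, it suffices to prove Theorem~\ref{thm:degree} for geometrically connected good covers.

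\begin{construction}\label{con:model}
By (A), after enlarging $K$ there is a geometrically connected good Galois cover $Y\to X$, with group $G$. Enlarging $K$ again, choose a $G$-equivariant projective regular model $\mY$ whose special fiber is a reduced divisor with simple normal crossings. After a ramified quadratic extension and minimal resolution, no element of $G$ which fixes a node exchanges its branches.

Given finitely many geometrically connected good covers, each with a semistable model, we may arrange that $\mY$ maps to all these models \cite{Liu}. Here the given models are kept over their original base rings.
\end{construction}

By (C), the log $F$-isocrystal $\mE$ of $\L|_Y$ is $G$-equivariant. A point $y\in\mY(\bar k)$ inherits a log structure, which the Teichm\"uller map lifts functorially to $W(\bar k)$. Evaluating $\mE$ on this lift gives an $n$-dimensional $F$-isocrystal $\mE_y$ over $\bar k$. The stabilizer $G_y$ acts on it linearly, commuting with Frobenius. Define
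\[
N_y=\ker\big(G_y\to\GL(\mE_y)\big),\qquad \Phi_y=G_y/N_y,\qquad d(\mY)=\lcm_{y}|\Phi_y|.
\]
Clearly $N_{gy}=gN_yg^{-1}$ for $g\in G$.

\begin{lemma}\label{lem:inertia}
Let $C$ be an irreducible component of $\mY_{\bar k}$, and let $P\subset G$ be the subgroup acting trivially on $C$.
\begin{enumerate}
\item The group $P$ is a $p$-group, and $N_C:=P\cap N_y$ does not depend on $y\in C(\bar k)$.
\item For every $y\in C(\bar k)$, the order of $\Phi_y$ divides $M(n,p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose regular parameters at $y$ of the form $u,\varpi$ if $y$ is a smooth point, and $u,v$ with $uv=\varpi$ and $C=\{v=0\}$ if $y$ is a node. In the second case, each $g\in G_y$ satisfies $gu=au$ and $gv=a^{-1}v$ for a unit $a$. In both cases, an element acting trivially on the tangent line of $C$ at $y$ acts unipotently on $\mathfrak m_y/\mathfrak m_y^2$. If its order is prime to $p$, it therefore acts trivially on the completed local ring, and is the identity. So $G_y$ is an extension of a cyclic group of order prime to $p$ by a $p$-group containing $P$.

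(1) For $g\in P$ we have $a|_C=1$ at each node of $C$. Thus $g$ acts trivially on $C$ with its induced log structure, and defines an automorphism of $\mE|_C$. Averaging over $\langle g\rangle$ gives an idempotent, whose image has constant rank because $C$ is connected. This rank is $n$ exactly when $g\in N_y$.

(2) An element of $\Phi_y$ commutes with Frobenius, so its characteristic polynomial has coefficients in $\Q_p$. For a prime $\ell\neq p$, a Sylow $\ell$-subgroup is cyclic, say of order $\ell^b$. A generator has a primitive $\ell^b$-th root of unity as an eigenvalue. This root has degree $f\le n$ over $\Q_p$, so $\ell^b$ divides $p^f-1$.

The traces of a Sylow $p$-subgroup lie in $\Q_p\cap\Q(\mu_{p^\infty})=\Q$. By Schur's theorem \cite[Theorem 2]{Ser}, a finite $p$-group with a faithful rational-valued character of degree $n$ has order dividing $p^{\mu(n,p)}$.
\end{proof}

\begin{lemma}\label{lem:criterion}
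Let $x\in X(L)$ with $L/K$ finite, and let $\tilde x\in Y(\overline K)$ be a point above $x$, specializing to $y$. Suppose that for every $\sigma\in I_L$ there is $g\in N_y$ with $\sigma\tilde x=g\tilde x$. Then $\L_x$ is semistable.
\end{lemma}

\begin{proof}
Let $L'/L$ be a finite Galois extension over which $\tilde x$ is defined. Applying (C) to $\tilde x\colon\Spec\mO_{L'}\to\mY$ identifies $\mE_y$ with the scalar extension of $D_{\mathrm{st},L'}(\L_x)$. The pair $(\sigma,g)$ is an automorphism of this morphism, compatible with the maps of the generic fibers to $X$. By functoriality, $\sigma$ acts trivially on $D_{\mathrm{st},L'}(\L_x)$ because $g$ acts trivially on $\mE_y$.
\end{proof}

\begin{lemma}\label{lem:lower}
Suppose that $X'=Y/H$ is good and that $\mY$ maps to a semistable model of $X'$ as in Construction~\ref{con:model}. Then $d(\mY)$ divides $[G:H]$.
\end{lemma}

\begin{proof}
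By (B) and (C), $\mE$ is $H$-equivariantly pulled back from that model. Hence $H\cap G_y\subset N_y$ for every $y$. Applying this to the translates of $y$, we see that all stabilizers for the action of $G_y$ on $G/H$ lie in $N_y$. So $|\Phi_y|$ divides the cardinality of every orbit.
\end{proof}

\section{Covers of minimal degree}\label{sec:cover}

\subsection{Construction of the cover}

\begin{lemma}\label{lem:gerbe}
Let $B$ be a smooth projective curve over $\bar k$ and let $Q$ be a finite $p$-group. A gerbe on $B$ which is \'etale locally the classifying stack of $Q$ has a global section.
\end{lemma}

\begin{proof}
We use induction on $|Q|$. The centers of the automorphism groups descend to a locally constant sheaf $\mathcal Z$ of abelian $p$-groups. The gerbe obtained by dividing out $\mathcal Z$ has a section by induction. The obstruction to lifting it lies in $H^2(B,\mathcal Z)$, which vanishes because $B$ has $p$-cohomological dimension at most $1$ \cite[X, 5.2]{SGA4}.
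\end{proof}

\begin{proposition}\label{prop:upper}
There is a good cover of degree $d=d(\mY)$.
\end{proposition}

\begin{proof}
We construct a $G$-equivariant finite locally free cover $\mY'\to\mY$ of degree $d$ such that
\begin{equation}\label{eq:stab}
G_{y'}=N_y\qquad\text{whenever }y'\in\mY'(\bar k)\text{ lies above }y.
\end{equation}
Let $\Sigma\subset\mY(\bar k)$ consist of the nodes, together with the smooth points whose stabilizer acts nontrivially on their component. This set is finite and $G$-stable. Steps 1--3 take place over $\bar k$.

\smallskip\noindent\textbf{Step 1} (The special points).
Fix a component $C$, with stabilizer $D\subset G$. Let $P$ and $N_C$ be as in Lemma~\ref{lem:inertia}, and put $Q=P/N_C$. For $y\in C(\bar k)$ we have $G_y\subset D$ and $N_yP/N_y\cong Q$.

The completion of the extension $\bar k(C)/\bar k(C/D)$ at $y$ is Galois with group $G_y/P$. Let $F_y$ be the fixed field of $N_yP/P$. Its degree $|\Phi_y|/|Q|$ divides $d/|Q|$. By weak approximation and Krasner's lemma, there is an \'etale $\bar k(C/D)$-algebra of degree $d/|Q|$ whose completion below each $y\in\Sigma\cap C$ is a product of copies of $F_y$.

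Let $B\to C/D$ be the corresponding smooth projective curve, and let $C_1$ be the normalization of $B\times_{C/D}C$. Then $C_1\to C$ is $D$-equivariant of degree $d/|Q|$ and \'etale above $\Sigma$, and $C_1/D=B$. For every $y$, the stabilizer of a point above $y$ is $N_yP$.

\smallskip\noindent\textbf{Step 2} (The generic inertia).
For $U$ \'etale over $B$, consider the groupoid of $D$-equivariant finite \'etale covers of $C_1\times_BU$ whose fiber at each point above $y$ is isomorphic to the $N_yP$-set $N_yP/N_y$.

Over the henselization of $B$ at a closed point, equivariant finite \'etale covers are the same as finite $N_yP$-sets. The set $N_yP/N_y$ restricts to the $P$-set $P/N_C$, which is the fiber prescribed outside $\Sigma$. Its automorphism group is $Q$, whether it is regarded as an $N_yP$-set or as a $P$-set. So these groupoids form a gerbe as in Lemma~\ref{lem:gerbe}. A global section is a finite \'etale cover $C'\to C_1$. The composite $C'\to C$ has degree $d$, is \'etale above $\Sigma$, and satisfies \eqref{eq:stab}.

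\smallskip\noindent\textbf{Step 3} (The nodes).
Do this for one component in each $G$-orbit, and translate by $G$. At a node $y$, the fibers over the two branches are free $\Phi_y$-sets with $d$ elements, and so are isomorphic. Choose an isomorphism for one node in each orbit, translate, and glue. We obtain an equivariant finite locally free cover of $\mY_{\bar k}$ satisfying \eqref{eq:stab}. It is \'etale outside a finite $G$-stable set $\Sigma'$ disjoint from $\Sigma$. After an unramified extension of $K$, the cover, its action, and all points above $\Sigma'$ are defined over $k$.

\smallskip\noindent\textbf{Step 4} (Lifting).
Let $y\in\Sigma'$ lie on $C$, so that $G_y=P$. The group $P$ acts trivially on $\widehat\mO_{\mY,y}/\varpi=k[[u]]$, and $N_C$ acts trivially on $C'$. Hence the completed cover is a disjoint union of $P$-schemes of the form
\[
(P/N_C)\times\Spec k[[u]][z]/(\phi),\qquad \phi\text{ monic}.
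\]
Let $p^a$ be the $p$-part of $|G|$. Replace the cover of $\mY_k$ by its pullback under the $a$-th power of absolute Frobenius. This preserves the degree, the equivariance, \'etaleness outside $\Sigma'$, and \eqref{eq:stab}. Each coefficient $c$ of $\phi$ is replaced by $c^{p^a}$. If $\tilde c\in\widehat\mO_{\mY,y}$ lifts $c$, then
\[
\Big(\prod_{g\in P}g\tilde c\Big)^{p^a/|P|}
\]
is a $P$-invariant lift of $c^{p^a}$. Thus the completed cover lifts $P$-equivariantly to $\widehat\mO_{\mY,y}$. Choose such a lift for one point in each orbit of $\Sigma'$, and translate.

We now patch, as in \cite{HS}. Modulo each power of $\varpi$, the cover lifts uniquely outside $\Sigma'$. On the punctured completion at a point of $\Sigma'$, this lift and the chosen one are \'etale lifts of the same cover, so they are uniquely isomorphic. Formal gluing and Grothendieck's existence theorem give $\mY'\to\mY$.

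\smallskip\noindent\textbf{Step 5} (Semistability).
The generic fiber $Y'$ is finite flat and generically \'etale over $Y$. Let $X'$ be the normalization of $Y'/G$. It has degree $d$ over $X$. Given $x'\in X'(L)$, choose $\tilde x'\in Y'(\overline K)$ above its image in $Y'/G$, with specialization $y'$ lying above $y$. For $\sigma\in I_L$ there is $g\in G$ with $\sigma\tilde x'=g\tilde x'$. Since $\sigma\tilde x'$ also specializes to $y'$, we have $g\in G_{y'}=N_y$. By Lemma~\ref{lem:criterion}, $\L_{x'}$ is semistable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}(1)]
Let $d(\L)$ be the least degree of a good cover. A cover $X_1$ of this degree is geometrically connected. Let $X_2$ be any geometrically connected good cover, and choose $\mY$ mapping to semistable models of both. By Lemma~\ref{lem:lower}, $d(\mY)$ divides both degrees. By Proposition~\ref{prop:upper}, $d(\mY)\ge d(\L)$. Hence $d(\L)=d(\mY)$. This integer divides the degree of $X_2$, and it divides $M(n,p)$ by Lemma~\ref{lem:inertia}. All its multiples are realized by ramified Kummer covers of $X_1$.
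\end{proof}

\subsection{Optimality}

\begin{lemma}\label{lem:example}
Let $\Phi$ be a finite $p$-group, or a cyclic group of order prime to $p$. After enlarging $K$, there is a $\Phi$-torsor over a smooth projective geometrically connected curve $X_\Phi$ with the following property. For every finite $K'/K$ there are a finite extension $L/K'$ and a point of $X_\Phi(L)$ at which $I_L$ surjects onto $\Phi$.
\end{lemma}

\begin{proof}
The group $\Phi$ is a Galois group over $\bar k((t))$. By \cite[Theorem 1.4.1]{Kat}, after enlarging $k$ there is a $\Phi$-Galois extension of $k(t)$ which is totally ramified at $t=0$. Define it by a monic polynomial in $k[t][z]$ which is Eisenstein at $t$. Lift this to a monic $\phi(t,z)\in\mO_K[t][z]$ whose lower coefficients are divisible by $t$.

Let $F^h$ be the henselization of $K(t)$ for the Gauss valuation. Then $\phi$ defines an unramified $\Phi$-Galois extension of $F^h$, and hence a $\Phi$-Galois extension of some finite subextension $F\subset F^h$. Choose $\psi\in F$ with a simple pole at each branch point. After multiplying $\psi$ by a high power of $p$, the function $1+\psi$ has a $|\Phi|$-th root in $F^h$. Adjoin this root to $F$, and let $X_\Phi$ be the resulting curve. By Abhyankar's lemma, $\phi$ defines an \'etale $\Phi$-cover of $X_\Phi$.

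The Berkovich local ring of $\P^1$ at the Gauss point is a henselian valued field \cite[Theorem 2.3.3]{Ber}, so it contains $F^h$. Therefore $t\colon X_\Phi\to\P^1$ has a section over an annulus $\{\delta<|t|<1\}$. If $L/K'$ is sufficiently ramified, a uniformizer $\varpi_L$ lies in this annulus and gives a point of $X_\Phi(L)$. The fiber of the torsor there contains a root of the Eisenstein polynomial $\phi(\varpi_L,z)$, which has degree $|\Phi|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}(2)]
By Minkowski, $\GL_n(\Z)$ has a subgroup $\Phi_0$ of order $p^{\mu(n,p)}$ \cite[Theorem 1]{Ser}. For $1\le f\le n$, let $\Phi_f=\mu_{p^f-1}\subset W(\F_{p^f})^\times\subset\GL_n(\Z_p)$. Lemma~\ref{lem:example} gives curves $X_{\Phi_i}$, carrying local systems of rank $n$ with finite monodromy.

After enlarging $K$, choose on each curve two disjoint closed disks over which the torsor is trivial. Join consecutive curves as follows: remove $\{|z|<1\}$ and $\{|z'|<1\}$ from one disk on each, and identify the remaining circles by $z'=1/z$. The result is a smooth proper rigid curve $X$, which is projective. The local systems glue to a $\Z_p$-local system $\L$. It is locally of finite monodromy, and so is de Rham.

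Let $X'\to X_{K'}$ be good, and suppose $\Phi_i\ne1$. The point $x\in X_{\Phi_i}(L)$ of Lemma~\ref{lem:example} lies outside the chosen disks, so it is a point of $X$. A semistable representation with finite image is unramified. Thus each residue field of the fiber $X'_x$ has degree over $L$ divisible by $|\Phi_i|$. Hence the degree of $X'$ is divisible by $\lcm_i|\Phi_i|=M(n,p)$.
\end{proof}

\section{Gluing and thickening}\label{sec:BT}

The rest of the article proves Theorem~\ref{thm:counter}, and is independent of \S\S\ref{sec:inertia}--\ref{sec:cover}.

\begin{definition}
A $\Z_p$-local system on a reduced rigid space is \emph{locally Barsotti--Tate} if there is an \'etale cover by affinoids $\Spa(R,R^\circ)$ on each of which it is the Tate module of a $p$-divisible group over $R^\circ$. A \emph{projective pair} $(Z^*,Z)$ consists of a reduced projective $K$-scheme $Z^*$ and a quasi-compact open subspace $Z\subset Z^{*,\an}$.
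\end{definition}

The first condition is local and is stable under pullback. It implies that all classical stalks are potentially crystalline. On a smooth space it therefore implies that the local system is de Rham \cite[Theorem 1.5]{LZ}.

\subsection{Gluing}

A \emph{chain} in $Z$ from $a\in Z(K)$ to $b\in Z(K)$ is a finite sequence of morphisms $c_i\colon\P^{1,\an}_K\to Z$ with $c_i(\infty)=c_{i+1}(0)$, starting at $a$ and ending at $b$. Finite \'etale covers and $\Z_p$-local systems on $\P^1_K$ are pulled back from $K$. So a chain defines a $\Gal_K$-equivariant \emph{transport} from the fiber at $a$ to the fiber at $b$. A \emph{loop} is a chain with $a=b$, and it defines an element of $\pi_1(Z,\bar a)$. Chains can be concatenated and reversed.

\begin{proposition}\label{prop:glue}
Let $(V^*,V)$ be a projective pair and let $\L$ be locally Barsotti--Tate on $V$. Let $f_0,f_1\colon W^*\to V^*$ be morphisms from a reduced projective scheme such that $W:=f_0^{-1}(V)=f_1^{-1}(V)$. Let $\theta\colon f_0^*\L\cong f_1^*\L$ be an isomorphism on $W$.

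Then there are a projective pair $(Z^*,Z)$, a closed immersion $V^*\subset Z^*$ with $V=Z\cap V^{*,\an}$, a locally Barsotti--Tate extension of $\L$ to $Z$, and for each $e\in W(K)$ a chain $t_e$ from $f_0(e)$ to $f_1(e)$, with the following properties.
\begin{enumerate}
\item The transport of $\L$ along $t_e$ is $\theta_e$.
\item For each finite \'etale cover $Y\to Z$ there is an isomorphism $f_0^*Y\cong f_1^*Y$ over $W$ whose fiber at each $e\in W(K)$ is the transport along $t_e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose closed immersions $j_0,j_1\colon W^*\to\P^r$ with disjoint images, and put $g_i=(f_i,j_i)\colon W^*\to V^*\times\P^r$. Let $\mathcal L$ be ample on $V^*\times\P^r$. The bundle
\[
\pi\colon J=\P(g_0^*\mathcal L\oplus g_1^*\mathcal L)\to W^*
\]
has disjoint sections $s_0,s_1$ with $s_i^*\mO(1)=g_i^*\mathcal L$, and $\mO(1)$ is ample. Let $Z^*$ be obtained by gluing $J$ to $V^*\times\P^r$ along the closed immersions $s_0\sqcup s_1$ and $g_0\sqcup g_1$ \cite{Fer}. It is reduced and proper. The bundles $\mO(1)$ and $\mathcal L$ glue to a line bundle which is ample on both closed pieces, so $Z^*$ is projective. Embed $V^*$ as $V^*\times\{o\}$ for some $o\in\P^r(K)$.

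On the open subscheme $Z_i^*=Z^*\setminus g_{1-i}(W^*)$, the first projection and $f_i\pi$ define a morphism $r_i\colon Z_i^*\to V^*$. Put $Z=r_0^{-1}(V)\cup r_1^{-1}(V)$. This open subspace is the image of $(V\times\P^r)\sqcup\pi^{-1}(W)$, so it is quasi-compact. The overlap $Z_0^*\cap Z_1^*$ is the disjoint union of an open part of $V^*\times\P^r$ and an open part of $J$. Glue $r_0^*\L$ to $r_1^*\L$ by the identity on the first part and by $\pi^*\theta$ on the second. The result is locally a pullback of $\L$, so it is locally Barsotti--Tate.

Let $t_e$ consist of a line in $\{f_0(e)\}\times\P^r$ from $o$ to $j_0(e)$, the fiber $\pi^{-1}(e)$, and a line in $\{f_1(e)\}\times\P^r$ from $j_1(e)$ to $o$. Then (1) holds by construction. For (2), the restrictions of $Y$ to $V\times\P^r$ and to $\pi^{-1}(W)$ are pulled back from $V$ and from $W$. Comparing them along $s_0$ and $s_1$ gives the isomorphism.
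\end{proof}

\begin{lemma}\label{lem:kill}
Let $(V^*,V)$ and $\L$ be as above, and consider finitely many loops at $w\in V(K)$ along which the transport of $\L$ is trivial. Then there is an extension $(Z^*,Z,\L)$ as in Proposition~\ref{prop:glue} such that these loops are trivial in $\pi_1(Z,\bar w)$.
\end{lemma}

\begin{proof}
Each loop is a map $f_0$ from a polygon of projective lines. Let $f_1$ be the constant map to $w$. The hypothesis gives $f_0^*\L\cong f_1^*\L$. Apply Proposition~\ref{prop:glue} to the disjoint union of the polygons. By (2), every finite \'etale cover of $Z$ is geometrically constant on each polygon.
\end{proof}

\subsection{Thickening}

Let $R$ be a reduced affinoid $K$-algebra. Since $K$ is discretely valued, $R^\circ$ is topologically of finite type over $\mO_K$ \cite[\S6.4.1]{BGR}. Moreover, the Tate module functor is fully faithful on $p$-divisible groups over $R^\circ$. Indeed, let $R'$ be the normalization of $R$. By Tate's theorem \cite[Theorem 4]{Tat}, a homomorphism over $R$ extends over the normal noetherian ring $R'^\circ$. The induced maps of Hopf algebras are then defined over $R\cap R'^\circ=R^\circ$.

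\begin{proposition}\label{prop:thicken}
Let $(Z^*,Z)$ be a projective pair and let $\L$ be locally Barsotti--Tate on $Z$. Then $\L$ is the pullback of a locally Barsotti--Tate local system along a morphism $Z\to X$, where $X$ is smooth, separated and quasi-compact.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1} (Tubes).
Embed $Z^*\subset\P^r$, with homogeneous equations $F_j$. Choose a quasi-compact open $\Omega\subset\P^{r,\an}$ with $\Omega\cap Z^{*,\an}=Z$. Choose an affinoid \'etale cover $U\to Z$ on which $\L=T_pH$ for a $p$-divisible group $H$ over $\mO(U)^\circ$.

An \'etale map is locally given by a square system of equations with invertible Jacobian \cite[1.7.1]{Hub}, and these equations can be lifted. After refining $U$, we may thus write $U=\widetilde U\times_\Omega Z$ with $\widetilde U$ affinoid and \'etale over $\Omega$. We may assume that each component of $\widetilde U$ maps to a standard unit polydisk of $\P^{r,\an}$. Replace $\Omega$ by the image of $\widetilde U$.

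Let $\Omega_\nu\subset\Omega$ be defined on each standard polydisk by the inequalities $|F_j|\le|p|^\nu$. For $i=0,1,2$, let $\widetilde U^i$ be the $(i+1)$-fold fiber product of $\widetilde U$ over $\Omega$. Its restrictions to $\Omega_\nu$ and to $Z$ are reduced affinoids, with rings $R^i_\nu$ and $R^i$. We claim that
\begin{equation}\label{eq:tube}
\varinjlim_\nu\ (R^i_\nu)^\circ/p^2\ \xrightarrow{\ \sim\ }\ (R^i)^\circ/p^2 .
\end{equation}
Every element of $R^i$ lifts to $\mO(\widetilde U^i)$. Moreover, a bound $|f|\le|c|$ with $c\in K^\times$ which holds over $Z=\bigcap_\nu\Omega_\nu$ holds over some $\Omega_\nu$, by compactness of the constructible topology. Taking $c=1$ gives surjectivity, and taking $c=p^2$ gives injectivity.

\smallskip\noindent\textbf{Step 2} (Extension modulo $p^2$).
By full faithfulness, the descent datum of $\L|_U$ comes from a descent datum on $H$ over the rings $(R^i)^\circ$. The three rings $(R^i)^\circ/p^2$ are finitely presented over $\mO_K$. So for large $\nu$ the inverses of \eqref{eq:tube} lift to homomorphisms
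\[
(R^i)^\circ/p^2\to(R^i_\nu)^\circ/p^2
\]
which commute with the coface maps. Fix such a $\nu$. By base change we obtain $p$-divisible groups $\overline H^i$ over $(R^i_\nu)^\circ/p^2$ with a descent datum. Their restriction to $Z$ is the reduction of $H$ with its descent datum.

\smallskip\noindent\textbf{Step 3} (Lifting).
The divided powers on the ideal $(p^2)$ are nilpotent modulo each power of $p$, also for $p=2$. The Dieudonn\'e crystal of $\overline H^i$ therefore gives a finite projective $(R^i_\nu)^\circ$-module $\mathcal V^i$, with Hodge filtration $\overline{\mathcal F}^i\subset\mathcal V^i/p^2$. By \'etale descent, the modules $\mathcal V^i[1/p]$ define a vector bundle $\mathcal V$ on $\Omega_\nu$.

Choose a decomposition $\mathcal V^i=\mathcal F\oplus\mathcal F'$ with $\mathcal F$ lifting $\overline{\mathcal F}^i$. Over a $p$-adically complete $p$-torsion-free $(R^i_\nu)^\circ$-algebra, the direct summands lifting $\overline{\mathcal F}^i$ are the graphs of the maps $p^2a$, for $a\colon\mathcal F\to\mathcal F'$. They are thus parametrized by a formal vector bundle $\mathfrak X^i$. Its generic fiber $X^i$ is an affinoid open subspace of the pullback of the Grassmannian $\mathrm{Gr}(\mathcal V)$, independent of the decomposition. These subspaces are compatible with the projections. So they are the preimages of a quasi-compact open subspace $X\subset\mathrm{Gr}(\mathcal V)$, which is smooth and separated.

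By Grothendieck--Messing theory \cite[V, 1.6]{Mes}, lifting a $p$-divisible group along a nilpotent divided power thickening is equivalent to lifting its Hodge filtration. Hence the tautological summand lifts $\overline H^i$ to $\mathfrak X^i$, compatibly with the descent datum. The Tate modules descend along $X^0\to X$ to a locally Barsotti--Tate local system. Finally, the Hodge filtration of $H$ defines a morphism $Z\to X$. By the same equivalence, the lifted group pulls back to $H$ with its descent datum.
\end{proof}

\section{An elliptic surface and a Siegel modular variety}\label{sec:blocks}

Fix an elliptic curve $E_0/K$ with good reduction. Put $q=p^2$ and $A_0=E_0^3$, with its product polarization. The group $\GL_3(\Z_p)$ acts on $T_pA_0=T_pE_0\otimes\Z_p^3$, commuting with $\Gal_K$.

\subsection{A pro-$p$ loop}

\begin{proposition}\label{prop:loop}
There are a projective pair $(S^*,S)$, a point $s\in S(K)$, a loop $u$ at $s$, and a locally Barsotti--Tate local system $\L_S$ on $S$, such that:
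\begin{enumerate}
\item the stalk of $\L_S$ at $s$ is $T_pA_0$, and the transport along $u$ is $e_{12}$;
\item the element $u$ has $p$-power order in every finite quotient of $\pi_1(S,\bar s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the family of plane cubics
\[
y^2+xy=x^3+t
\]
over $\mO_K[t]$. It has $c_4=1$ and $j=-1/(t(1+432t))$, so all fibers are smooth or nodal. The fiber at $t=0$ has a split node. Write $f$ for the projection of the family over $k[t]$. Let $\overline B\subset\mathbb A^1_k$ be the open set where the Hasse invariant is invertible, that is, where Frobenius generates the line bundle $R^1f_*\mO$. It contains $0$.

Let $\mathfrak S\to\mathfrak B$ be the $p$-adic completion of the family over $\overline B$, and let $S\to B$ be its generic fiber. Let $S^*$ be the closure of the surface in $\P^2_K\times\P^1_K$. Let $s$ be the origin of the fiber $t=0$, and let $u$ be the loop in this fiber which passes once through the node.

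(1) Over $\overline B$, the Artin--Schreier sequence shows that $R^1f_*\Z/p$ is locally constant of rank $1$ and that $R^2f_*\Z/p=0$. By d\'evissage, $\Lambda=(R^1f_*\Z_p)^\vee$ is lisse of rank $1$. By the Leray spectral sequence, there is a unique $f^*(\Lambda/p^a)$-torsor on $\mathfrak S_k$, trivialized along the zero section, whose class in $H^0(\overline B,R^1f_*f^*(\Lambda/p^a))=\mathrm{End}(\Lambda/p^a)$ is the identity. As $a$ varies, these torsors define an extension
\[
0\to f^*\Lambda\to\mathbb V\to\Z_p\to0
\]
which is split along the zero section. It lifts uniquely to $\mathfrak S$. The stalk of $\Lambda$ at $0$ is generated by the class of $u$, and has trivial Galois action because the node is split. Thus $\mathbb V_s=\Z_p^2$, and $u$ acts by $e_{12}$ in a suitable basis. Take $\L_S=T_pE_0\otimes(\mathbb V\oplus\Z_p)$. This is the Tate module of a $p$-divisible group on $\mathfrak S$.

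(2) Finite \'etale covers of $S$ are those of the cubic over $\Spec\mO(B)$. This family is proper and flat, with geometrically connected and reduced fibers. By the homotopy exact sequence \cite[X, 1.4]{SGA1}, the fundamental groups of all geometric fibers have the same image $Q_0$ in a given finite quotient of $\pi_1(S,\bar s)$. The fiber $t=0$ shows that $Q_0$ is generated by $u$.

Suppose that a prime $\ell\ne p$ divides $|Q_0|$. The full Tate module of the generic fiber surjects onto the cyclic group $Q_0$, and the kernel is Galois stable. So the generic fiber has a rational subgroup of order $\ell$. It has good reduction at the Gauss valuation of $B$, and hence our elliptic curve over $k(t)$ has such a subgroup too. Therefore $j\colon\P^1_{\bar k}\to\P^1_{\bar k}$, which has degree $1$ or $2$, factors through $X_0(\ell)_{\bar k}$. But by Igusa's theorem this curve is irreducible, of degree $\ell+1\ge3$ over the $j$-line \cite{KM}. This is a contradiction.
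\end{proof}

\subsection{The locus of potentially good reduction}

Let $\sA$ be the moduli space over $K$ of principally polarized abelian threefolds $A$ with an isomorphism $A_0[q]\cong A[q]$ respecting the Weil pairings. It is a smooth geometrically connected quasi-projective variety of dimension $6$. It carries a universal family, and a point $w\in\sA(K)$ given by $A_0$. We have $\pi_1(\sA,\bar w)=\Pi\rtimes\Gal_K$. The congruence subgroup property for $\Sp_6(\Z)$ \cite{BMS} says that the action on the full Tate module $TA_0$ identifies
\begin{equation}\label{eq:Pi}
\Pi=\Pi_p\times\prod_{\ell\ne p}\Sp_6(\Z_\ell),\qquad \Pi_p=\ker\big(\Sp_6(\Z_p)\to\Sp_6(\Z/q)\big).
\end{equation}
Note that $\Pi_p$ is a pro-$p$ group.

Let $\sM$ be the coarse moduli scheme without level structure over $\mO_K$, and let $\sM^*$ be its minimal compactification. The scheme $\sM^*$ is projective, and the boundary $\partial=\sM^*\setminus\sM$ has fibers of dimension $3$ \cite[V, 2.3]{FC}. Let $\sA^\circ\subset\sA^\an$ be the preimage, under the finite map $\sA\to\sM_K$, of the locus specializing to $\sM_k$. It is a quasi-compact open subspace, and its classical points are those with potentially good reduction.

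The local system $T_pA$ on $\sA^\circ$ is locally Barsotti--Tate. Indeed, after adding a full level structure of order at least $3$ and prime to $p$, the family is pulled back from the $p$-adic completion of a fine moduli scheme over $\mO_K$.

We do not compute $\pi_1(\sA^\circ)$, and use complete subvarieties instead. Let $\mathscr T$ be the set of reduced closed subschemes $T\subset\sA$ which contain $w$, are proper over $K$, and satisfy $T^\an\subset\sA^\circ$. It is closed under finite unions. Call $T\in\mathscr T$ \emph{large} if it is geometrically connected and $\pi_1(T,\bar w)\to\pi_1(\sA,\bar w)$ is an isomorphism.

\begin{lemma}\label{lem:lefschetz}
Every $T\in\mathscr T$ is contained in a large member of $\mathscr T$.
\end{lemma}

\begin{proof}
The closure $\overline T$ of the image of $T$ in $\sM^*$ does not meet $\partial_k$. For a sufficiently divisible power $\mathcal L$ of an ample bundle on $\sM^*$, there are four sections of $\mathcal L|_{\partial_k}$ without common zero. By Serre vanishing, they lift to sections on $\sM^*$ which vanish on $\overline T$. The common zero locus of the lifts is proper over $\mO_K$ and misses $\partial_k$, so it lies in $\sM$. Its reduced preimage $T'\subset\sA$ therefore belongs to $\mathscr T$ and contains $T$.

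We may take $\mathcal L$ very ample. Then $T'$ is the preimage of a linear subspace $H$ of codimension at most $4$ under a quasi-finite map $\sA\to\P^r$. To compare geometric fundamental groups, we may work over $\mathbb C$. The Lefschetz theorem of Goresky--MacPherson \cite[II, \S\S1.1--1.2]{GM} says that the preimage of a small $\delta$-neighborhood of $H$ has the same $\pi_i$ as the smooth variety $\sA(\mathbb C)$ for $i<\dim\sA-\operatorname{codim}H$. This covers $i=0,1$.

Since $H$ misses the boundary, these preimages form a basis of neighborhoods of the compact set $T'(\mathbb C)$. By triangulation, this set also has a basis of neighborhoods which deformation retract onto it. Hence $T'(\mathbb C)$ is connected and has the same fundamental group as $\sA(\mathbb C)$.
\end{proof}

For large $T$, define
\begin{equation}\label{eq:beta}
\beta\colon\pi_1(\sA,\bar w)\cong\pi_1(T,\bar w)=\pi_1(T^\an,\bar w)\to\pi_1(\sA^\circ,\bar w).
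\end{equation}
By Lemma~\ref{lem:lefschetz}, this does not depend on $T$. By the same lemma, for every connected $T\in\mathscr T$ the map $\pi_1(T^\an,\bar w)\to\pi_1(\sA^\circ,\bar w)$ is the composite of $\beta$ with $\pi_1(T,\bar w)\to\pi_1(\sA,\bar w)$.

\subsection{Hecke correspondences}\label{ss:hecke}

Let $\SO_3$ be the special orthogonal group of $x^2+y^2+z^2$. Let $\Delta\subset\SO_3(\Q)$ be the group of $p$-integral matrices congruent to $1$ modulo $q$. Each $h\in\Delta$ is a prime-to-$p$ quasi-isogeny of $A_0$, defined over $K$, which preserves the polarization and the level structure.

The stabilizer of the lattice $h^{-1}TA_0$ in $\pi_1(\sA,\bar w)$ is $\Pi_h\rtimes\Gal_K$, where $\Pi_h=\Pi\cap h^{-1}\Pi h$. It defines a finite \'etale cover $f_0\colon\sA_h\to\sA$ with a $K$-point $w_h$ above $w$. Over $\sA_h$, this self-dual lattice defines a quasi-isogeny from $f_0^*A$ to another principally polarized family with level structure. Its classifying map $f_1\colon\sA_h\to\sA$ is the second finite \'etale projection of the Hecke correspondence. We have
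\[
f_1(w_h)=w,\qquad f_{1*}(\gamma)=h\gamma h^{-1}\quad(\gamma\in\Pi_h),\qquad f_0^{-1}(\sA^\circ)=f_1^{-1}(\sA^\circ).
\]
The quasi-isogeny induces an isomorphism $\theta_h\colon f_0^*T_pA\cong f_1^*T_pA$, whose stalk at $w_h$ is $h$.

Fix a projective compactification $\sA^*$ of $\sA$, and one $\sA_h^*$ of $\sA_h$ to which $f_0$ and $f_1$ extend. Since $f_i\colon\sA_h\to\sA$ is proper, the preimage of $\sA$ under either extension is $\sA_h$. So these data satisfy the hypotheses of Proposition~\ref{prop:glue}.

\begin{lemma}\label{lem:H}
There is a finite set $\mathcal H\subset\Delta$ such that, for every prime $\ell\ne p$, the reductions of the $\ell$-integral elements of $\mathcal H$ generate a subgroup of $\GL_3(\F_\ell)$ which is not a $p$-group.
\end{lemma}

\begin{proof}
The group $\SO_3$ is rational, so it satisfies weak approximation. In particular $\Delta$ is dense in $\SO_3(\mathbb R)$, and contains elements $h_1,h_2$ whose sixth powers do not commute. For $\ell\neq p$, a finite $p$-subgroup of $\GL_3(\overline\F_\ell)$ is conjugate to a group of monomial matrices, so sixth powers commute in it. Thus $h_1,h_2$ suffice for all but finitely many $\ell$.

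For each remaining $\ell$, choose a signed permutation matrix in $\SO_3(\Z)$ whose underlying permutation has order $2$ if $p\ne2$, and order $3$ if $p=2$. Add to $\mathcal H$ an element of $\Delta$ congruent to this matrix modulo $\ell$.
\end{proof}

\subsection{Points with persistent bad reduction}

\begin{lemma}\label{lem:bad}
For every finite $K'/K$ there are a finite extension $L/K'$ and an elliptic curve $E/L$, with potentially good reduction and $E[q]\subset E(L)$, such that $V_pE$ is not semistable over any extension of $L$ of $p$-power degree.
\end{lemma}

\begin{proof}
For a curve with potentially good reduction, inertia acts on $D_{\mathrm{pst}}(V_pE)$ and on $T_\ell E$ (for $\ell\ne p$) through the automorphism group of the reduction, and this group acts faithfully on both. So $V_pE$ is semistable exactly when $E$ has good reduction. Choose a finite extension $L_0/K'(\zeta_p)$ whose residue field contains $\F_{p^2}$, and whose normalized valuation $v$ has $e=v(p)$ divisible by $3(p-1)$. Let $\varpi_0$ be a uniformizer.

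Suppose first that $p$ is odd. The Hasse invariant is a coordinate on the deformation space of a supersingular curve \cite[12.4.3]{KM}. So there is an elliptic curve $E_1/\mO_{L_0}$ with supersingular reduction and Hasse invariant of valuation $(p-1)/2$. The Newton polygon of multiplication by $p$ on its formal group has vertices $(1,e)$, $(p,(p-1)/2)$ and $(p^2,0)$. Hence the nonzero points $z$ of the canonical subgroup have valuation $e/(p-1)-1/2$.

Inertia acts on this subgroup by the character $\sigma\mapsto\sigma(z)/z$, reduced modulo the maximal ideal. Since $v(z)\in\frac12+\Z$, this is the quadratic character $\chi$ of $L_0(\sqrt{\varpi_0})$. As $\zeta_p\in L_0$, inertia acts by $\chi$ on the quotient of $E_1[p]$ as well. Let $E$ be the twist of $E_1$ by $\chi$. Then inertia acts unipotently on $E[p]$, so the ramification index of $L=L_0(E[q])$ over $L_0$ is a power of $p$. Thus $\chi$ remains ramified, and $E$ has bad reduction, over every extension of $L$ of $p$-power degree.

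If $p=2$, let $E$ be the curve $y^2=x(x-1)(x-\varpi_0)$. Then $v(j(E))=8e-2$ is positive and prime to $3$, and $L=L_0(E[4])$ has $2$-power degree over $L_0$. A curve with good reduction has $v(j)=3v(c_4)$. So $E$ has bad reduction over every extension of $L_0$ of degree prime to $3$.
\end{proof}

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:proof}

Fix $\mathcal H$ as in Lemma~\ref{lem:H}, and an integer $m$ prime to $p$ such that $\mathcal H\subset\Gamma:=\SL_3(\Z[1/m])$. The $S$-arithmetic group $\Gamma$ is finitely presented. Fix a finite presentation whose generators include $e_{12}$ and $\mathcal H$.

\begin{construction}\label{con:Z}
Start from $V=\sA^\circ\sqcup S$, with the local system $\L$ given by $T_pA$ and $\L_S$. Apply Proposition~\ref{prop:glue} to the disjoint union of the following data.
\begin{itemize}
\item For each $h\in\mathcal H$, the Hecke correspondence of \S\ref{ss:hecke}. The point $w_h$ gives a loop $t_h$ at $w$ with transport $h$.
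\item For each generator $g$ of $\Gamma$, a point sent to $w$ by both maps, with $\theta=g$. This gives a loop $a_g$ at $w$ with transport $g$.
\item A point sent to $w$ and to $s$, with $\theta$ the identity of $T_pA_0$. Conjugating $u$ by the resulting chain gives a loop $u'$ at $w$ with transport $e_{12}$.
\end{itemize}
The transport of $\L$ is trivial along the relators of $\Gamma$ written in the $a_g$, along the loops $t_ha_h^{-1}$, and along $u'a_{e_{12}}^{-1}$. Apply Lemma~\ref{lem:kill} to these loops, and call the result $(Z^*,Z,\L)$.
\end{construction}

By construction, $g\mapsto a_g$ defines a homomorphism $\alpha\colon\Gamma\to\pi_1(Z,\bar w)$ with $\alpha(h)=t_h$ for $h\in\mathcal H$, and $\alpha(e_{12})=u'$. We also write $\beta$ for the composite of \eqref{eq:beta} with the map to $\pi_1(Z,\bar w)$. We claim that
\begin{equation}\label{eq:relation}
\alpha(h)\,\beta(\gamma)\,\alpha(h)^{-1}=\beta(h\gamma h^{-1})\qquad(h\in\mathcal H,\ \gamma\in\Pi_h).
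\end{equation}
Indeed, let $T$ be large. Then $T_h=f_0^{-1}(T)\subset\sA_h$ is proper and geometrically connected, with geometric fundamental group $\Pi_h$. Both $f_0(T_h)$ and $f_1(T_h)$ belong to $\mathscr T$. So the two maps $T_h^\an\to Z$ send $\gamma$ to $\beta(\gamma)$ and to $\beta(h\gamma h^{-1})$. By Proposition~\ref{prop:glue}(2), $t_h$ conjugates the first element into the second.

\begin{proposition}\label{prop:prop}
The image of $\beta(\Pi)$ in every finite quotient $Q$ of $\pi_1(Z,\bar w)$ is a $p$-group.
\end{proposition}

\begin{proof}
We regard $\alpha$ and $\beta$ as maps to $Q$. By Proposition~\ref{prop:loop}(2), $\alpha$ kills $e_{12}(p^a)$ for some $a\ge1$. Taking commutators and conjugates, it kills $e_{ij}(p^ac)$ for all $i\ne j$ and all $c\in\Z[1/m]$. By Bass--Milnor--Serre \cite{BMS}, these matrices normally generate the kernel of $\Gamma\to\SL_3(\Z/p^a)$. Consequently $\alpha(h)$ has $p$-power order for every $h\in\Gamma$ congruent to $1$ modulo $p$.

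By \eqref{eq:Pi}, it suffices to show that $\beta$ kills $\Sp_6(\Z_\ell)$ for each $\ell\ne p$. Suppose that its image $Q_\ell$ is nontrivial. The group $\Sp_6(\Z_\ell)$ is topologically perfect, and is an extension of the simple group $\PSp_6(\F_\ell)$ by a prosolvable group; this includes $\ell=2$. So the reduction map is its only surjection onto a finite simple group, up to isomorphism. It follows that the reduction map factors through $Q_\ell$.

Let $h$ lie in the group generated by the $\ell$-integral elements of $\mathcal H$. For each such generator, the factor $\Sp_6(\Z_\ell)$ is contained in the corresponding group $\Pi_h$ and is stable under conjugation. Thus \eqref{eq:relation} holds for $h$ and all $\gamma\in\Sp_6(\Z_\ell)$. Since $\alpha(h)^{p^b}=1$ for some $b$, conjugation by $h^{p^b}$ is trivial on $Q_\ell$, and hence on $\PSp_6(\F_\ell)$. Therefore $h^{p^b}\equiv\pm1\pmod\ell$, and $\det h=1$ forces $h^{p^b}\equiv1\pmod \ell$. So the reduction of this group modulo $\ell$ is a $p$-group, contrary to Lemma~\ref{lem:H}.
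\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Apply Proposition~\ref{prop:thicken} to Construction~\ref{con:Z}. Let $X$ be the connected component of the resulting space which contains the image of $w$, and write $\L$ for the local system on it. The space $X$ is smooth, separated and quasi-compact. It has a $K$-point, so it is geometrically connected. The local system $\L$ is locally Barsotti--Tate of rank $6$, hence de Rham, and its stalk at the image of $w$ is the crystalline representation $T_pA_0$.

Let $Y\to X$ be a finite \'etale surjection. Let $Q$ be the finite quotient through which $\pi_1(Z,\bar w)$ acts on the fiber of $Y$. Choose a finite extension $K'/K$ such that $\Gal_{K'}$ acts trivially on $E_0[q]$ and $\beta(\Gal_{K'})$ has trivial image in $Q$. By Proposition~\ref{prop:prop}, the image of $\Pi\rtimes\Gal_{K'}$ in $Q$ is a $p$-group.

Take $L/K'$ and $E$ as in Lemma~\ref{lem:bad}. Since $E[q]$ and $E_0[q]$ are constant over $L$, the threefold $E\times E_0^2$ defines a point $x\in\sA^\circ(L)$. By Lemma~\ref{lem:lefschetz}, $x$ lies on a large $T$; in particular, it maps to the component $X$. The action of $\Gal_L$ on the fiber of $Y$ at $x$ factors through
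\[
\pi_1(T_{K'})\cong\Pi\rtimes\Gal_{K'}\xrightarrow{\ \beta\ }Q,
\]
and so through a $p$-group. Hence $x$ lifts to a point of $Y(L')$ for an extension $L'/L$ of $p$-power degree.

The rational stalk of $\L$ at this point has $V_pE|_{\Gal_{L'}}$ as a direct summand, so it is not semistable. Since semistability is preserved by finite extensions of the field, $\L$ is not semistable at the underlying classical point of $Y$.
\end{proof}

\begin{thebibliography}{ABLRS}

\bibitem[ABLRS]{ABLRS} J. Ansch\"utz, G. Bosco, A.-C. Le Bras, J. E. Rodr\'iguez Camargo, P. Scholze, \emph{Analytic de Rham stacks of Fargues--Fontaine curves}, arXiv:2510.15196.

\bibitem[Bei]{Bei} A. Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).

\bibitem[Ber]{Ber} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

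\bibitem[BMS]{BMS} H. Bass, J. Milnor, J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).

\bibitem[DLMS]{DLMS} H. Du, T. Liu, Y. S. Moon, K. Shimizu, \emph{Log prismatic $F$-crystals and purity}, arXiv:2404.19603.

\bibitem[DMY]{DMY} H. Diao, Y. S. Moon, Z. Yao, \emph{A $p$-adic monodromy theorem for curves}, arXiv:2609.11106.

\bibitem[Du]{Du} H. Du, \emph{$p$-adic Hodge theory of de Rham local systems, II: semistable reduction theorem and monodromy}, arXiv:2612.02411.

\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fer]{Fer} D. Ferrand, \emph{Conducteur, descente et pincement}, Bull. Soc. Math. France 131 (2003).

\bibitem[GM]{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[GY]{GY} H. Guo, Z. Yang, \emph{Pointwise criteria of $p$-adic local systems}, arXiv:2409.19742.

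\bibitem[HS]{HS} D. Harbater, K. Stevenson, \emph{Patching and thickening problems}, J. Algebra 212 (1999).

\bibitem[Hub]{Hub} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Kat]{Kat} N. Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier 36 (1986).

\bibitem[KK]{KK} M. Kapovich, J. Koll\'ar, \emph{Fundamental groups of links of isolated singularities}, J. Amer. Math. Soc. 27 (2014).

\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton, 1985.

\bibitem[Liu]{Liu} Q. Liu, \emph{Stable reduction of finite covers of curves}, Compos. Math. 142 (2006).

\bibitem[LL]{LL} B. Lawrence, S. Li, \emph{A counterexample to an optimistic guess about \'etale local systems}, arXiv:2002.03799.

\bibitem[LZ]{LZ} R. Liu, X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

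\bibitem[Mes]{Mes} W. Messing, \emph{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Phi]{Phi} S. Philip, \emph{On the degree of semi-stable reduction}, arXiv:2107.13613.

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Bounds for the orders of the finite subgroups of $G(k)$}, in Group representation theory, EPFL Press, 2007.

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck, J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, tome 3, Lecture Notes in Math. 305, Springer, 1973.

\bibitem[Shi1]{Shi1} K. Shimizu, \emph{Constancy of generalized Hodge--Tate weights of a local system}, Compos. Math. 154 (2018).

\bibitem[Shi2]{Shi2} K. Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. 158 (2022).

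\bibitem[SZ]{SZ} A. Silverberg, Yu. G. Zarhin, \emph{Subgroups of inertia groups arising from abelian varieties}, arXiv:alg-geom/9706002.

\bibitem[Tat]{Tat} J. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967.

\bibitem[Tol]{Tol} D. Toledo, \emph{Examples of fundamental groups of compact K\"ahler manifolds}, Bull. London Math. Soc. 22 (1990).

\end{thebibliography}

\end{document}
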